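\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cEbar}{\overline{\cE}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\tw}{{}^{\sigma}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\tors}{\mathrm{tors}}
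\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Spec}{Spec}

\title[$K$-groups of an elliptic curve over a function field]
{Finiteness theorems for the $K$-groups of an elliptic curve
over a global field of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $K$-groups of an elliptic curve $E$ over a global
function field contain no nonzero divisible subgroup. The boundary map
on $K_n(E)$ has finite kernel for $n\ge1$ and finite cokernel for
$n\ge2$, and we compute their orders when the minimal model is not
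smooth over the base curve. In particular, $K_2(E)$ has finite rank and
Bloch's group $V(E)$ is torsion. We also prove the conjectures of
Parshin and Bass for every smooth projective surface over a finite field
that is not of general type.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a global field $k$ of characteristic
$p>0$. Kondo and Yasuda \cite{KY} proved that the maximal divisible
subgroups of $K_1(E)$ and $K_2(E)$ are $\Q$-vector spaces, and they
studied the quotients by these subgroups. Their method gives no bound on
the dimensions of the two vector spaces. Here we prove that both are
zero, and we treat all the groups $K_n(E)$. The results are stated in
Section~\ref{sec:statements}. Their extension to higher genus, and the
case that we cannot reach, are discussed in Section~\ref{sec:genus}.

\subsection{Background and conjectures}

Bass's conjecture predicts that the $K$-groups of a regular scheme of
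finite type over $\Z$ are finitely generated. Parshin's conjecture
predicts that $K_n(S)$ is torsion for $n\ge1$ when $S$ is smooth and
projective over a finite field. In terms of motivic cohomology, it says
that $H^i_\cM(S,\Q(j))=0$ for $i\ne2j$. For such $S$ the two conjectures
are equivalent in positive degrees \cite[Corollary~1.2]{GKR}.

For a smooth projective curve $X$ over a global field $k$, set
\[
SK_1(X)=H^3_\cM(X,\Z(2)),\qquad V(X)=\Ker[SK_1(X)\to k^\times],
\]
where the arrow is the norm. Bloch conjectured that $V(X)$ is torsion
\cite[Remark~1.24]{Bl}. In positive characteristic this conjecture, and
the finiteness of the rank of $K_2(X)$, follow from Parshin's conjecture
for a regular model of $X$.

\subsection{Known results}

For curves over finite fields the conjectures of Bass and Parshin are
theorems of Quillen and Harder. Following Soul\'e \cite{So} and Geisser
\cite{Ge}, Kahn \cite{Ka} proved Parshin's conjecture for varieties of
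abelian type that satisfy the Tate conjecture. The latter is proved for
abelian varieties over finite fields in the recent preprint \cite{OAI}.
Among surfaces, the known cases include those dominated by a product of
curves, such as abelian and Kummer surfaces, and supersingular K3
surfaces; see \cite[Appendix]{Gr} and \cite{GKR}. In these cases the
Chow motive is finite-dimensional in the sense of Kimura. To our
knowledge finite-dimensionality is open for general elliptic surfaces
and general K3 surfaces, and so is the Tate conjecture for elliptic
surfaces. We assume neither. The results on $V(X)$ of Raskind \cite{Ra}
and Hiranouchi \cite{Hi}, like those of \cite{KY}, do not detect
uniquely divisible subgroups.

The recent note \cite{Su} announces the conjectures of Tate and Parshin
in full. Its Proposition~3.12 asserts that infinite suspension commutes
with the $\ell$-adic completion of the unit motive. The argument given
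there tests this only modulo $\ell$, which does not control the rational
part. We therefore regard these conjectures as open, and we use nothing
from \cite{Su}.

\subsection{Removing the divisible part}\label{sec:method}

The Frobenius endomorphism $F$ of a surface $S$ over $\F_q$ acts on
$H^i_\cM(S,\Q(j))$ as $q^j$. As in Soul\'e's work, we obtain a vanishing
theorem from a polynomial $P$ with $P(q^j)\ne0$ such that $P(F)$ acts as
zero. By the argument of Bloch and Srinivas \cite{BS}, it is enough that
$P(F)$ kill the generic zero-cycle of $S$ modulo cycles lying on curves
defined over $\F_q$.

We find such a polynomial on the total space of a Drinfeld modular
curve. The Drinfeld modules that receive an isogeny of bounded degree
from a given one form a zero-cycle. On one hand, this cycle is a
polynomial in $F$ whose coefficients are Hecke operators, namely a
truncated $L$-function. On the other hand, it is a Chern class. The
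roots are then controlled by the convergence of an Euler product.
Drinfeld's modularity theorem carries the result to elliptic surfaces,
and covering families of genus one curves carry it to K3 surfaces.

Relations of this kind go back to the Stickelberger theorems of Coleman
\cite{Co} and Anderson \cite{An} in rank one. For Drinfeld modules of
arbitrary rank over $\F_q[t]$, the relation is due to \'Alvarez
\cite[Theorem~1]{Al}, who applied it to Picard groups and cusp forms. We
need it over an arbitrary base curve, and we prove that version in
Section~\ref{sec:drinfeld}.

\subsection{Statement of results on $K$-groups}\label{sec:statements}

Let $\F_q$ be the field of constants of $k$, and let $C$ be the smooth
projective curve with function field $k$. Let $f:\cE\to C$ be the
minimal regular model of $E$. The localization sequence reads
\begin{equation}\label{eq:loc}
K_n(\cE)\to K_n(E)\xrightarrow{\partial_n}
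\bigoplus_{\wp}G_{n-1}(\cE_\wp)\to K_{n-1}(\cE),
\end{equation}
where $\wp$ runs over the closed points of $C$. Let $r$ be the number of
places at which $E$ has split multiplicative reduction.

\begin{thm}\label{thm:E}
Let $E$ be any elliptic curve over $k$.
\begin{enumerate}
\item The kernel of $\partial_n$ is finite for $n\ge1$, and its cokernel
is finite for $n\ge2$.
\item For $n\ge1$, the group $K_n(E)$ has no nonzero divisible subgroup.
\item We have $\dim_\Q K_2(E)\otimes\Q=r$, and $K_n(E)$ is torsion for
$n\ge3$.
\item The group $V(E)$ is torsion.
\end{enumerate}
\end{thm}

To state the orders, put $G=\Gal(\Fbar_q/\F_q)$ and
$T=E(k\Fbar_q)_\tors$. For a variety $Y$ over $\F_q$, write
$\overline Y=Y\otimes\Fbar_q$ and
\[
L(h^i(Y),s)=\det\bigl(1-q^{-s}\Frob;\,H^i_\et(\overline Y,\Q_\ell)\bigr),
\]
where $\Frob$ is the geometric Frobenius and $\ell\ne p$. Let $L(E,s)$ be
the $L$-function of $E$. For $m\ge1$, set
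\[
T'_{(m)}=\bigoplus_{\ell\ne p}(T\otimes\Z_\ell(m))^G,\qquad
\Pi_m=\prod_D(|\F_D|^m-1).
\]
Here $D$ runs over the irreducible components of closed fibers that do
not meet the zero section, and $\F_D$ is the field of constants of the
function field of $D$. Finally, let $\Reg_m$ be the index of the image of
$K_{2m}(E)$ in the quotient of $\bigoplus_\wp G_{2m-1}(\cE_\wp)$ by its
torsion subgroup. This quotient is $\Z^r$ for $m=1$. It is zero for
$m\ge2$, so that $\Reg_m=1$ in that case.

\begin{thm}\label{thm:orders}
Suppose that $f$ is not smooth, and let $m\ge1$.
\begin{enumerate}
\item The kernel of $\partial_{2m}$ has order $|L(h^1(C),-m)|^2$, and
$\partial_{2m+1}$ is surjective.
\item The kernel of $\partial_{2m-1}$ has order
\[
\frac{(q^m-1)^2\,|T'_{(m)}|\cdot|L(E,1-m)|}{\Reg_m}.
\]
\item The cokernel of $\partial_{2m}$ has order
$(q^m-1)^2\,\Pi_m\Reg_m/|T'_{(m)}|$.
\end{enumerate}
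\end{thm}

The corresponding result for surfaces covers every elliptic surface and
every K3 surface, in every characteristic.

\begin{thm}\label{thm:S}
Let $S$ be a smooth projective geometrically connected surface over
$\F_q$ that is not of general type.
\begin{enumerate}
\item The group $H^i_\cM(S,\Z(j))$ is finite for $i\ne2j$, and $K_n(S)$
is finite for $n\ge1$.
\item If $S'$ is an integral surface over $\F_q$ birational to $S$, then
$G_n(S')$ is finitely generated for all $n$.
\end{enumerate}
\end{thm}

\subsection{Comparison with the formulas of Kondo and Yasuda}

For $m=1$ and modulo divisible subgroups, the three orders in
Theorem~\ref{thm:orders} are the subject of
\cite[Theorems~1.1 and~1.2]{KY}. The formulas stated there are ours
without the factor $\Reg_1$. This factor is $1$ when $r=0$, but it cannot
be omitted in general: Example~\ref{ex:reg} gives a curve over $\F_5(t)$
for which $4$ divides $\Reg_1$. The discrepancy appears to arise in the
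last lemma of \cite[\S6.5]{KY}, where residues of Brauer classes along
bad fibers are treated as unramified at the nodes. We quote from
\cite{KY} only results on projective surfaces, which do not depend on
that lemma.

\subsection{Higher genus}\label{sec:genus}

Let $X$ be a smooth projective geometrically connected curve over $k$.
Consider the following condition.

\medskip\noindent
(H)\quad Every simple factor $B$ of the Jacobian of $X_{\overline k}$ is
of one of two kinds. Either $B$ is isogenous to an abelian variety
defined over $\Fbar_q$, or $\End(B)\otimes\Q$ contains a field of degree
$\dim B$ and $B$ fails to have potentially good reduction at some place.
\medskip

An elliptic curve with nonconstant $j$-invariant is of the second kind,
since $j$ has a pole. Thus (H) holds whenever the Jacobian is
geometrically isogenous to a product of elliptic curves.

Let $\cX$ be a regular model of $X$, projective and flat over $C$. For a
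reduced curve $Z$, let $\Gamma(Z)$ be the following bipartite graph. Its
vertices are the irreducible components and the singular points of $Z$.
Its edges are the closed points of the normalization that lie over
singular points. Put
$r(\cX)=\sum_\wp b_1(\Gamma(\cX_{\wp,\mathrm{red}}))$. By the
classification of singular fibers, $r(\cE)=r$.

\begin{thm}\label{thm:X}
If $X$ satisfies \textup{(H)}, then the assertions of
Theorem~\ref{thm:E} hold for $X$, $\cX$ and $r(\cX)$, and those of
Theorem~\ref{thm:S} hold for $S=\cX$.
\end{thm}

One expects this for all curves $X$, and we do not prove it in that
generality. Our method needs an algebraic correspondence between $X$ and
a Drinfeld modular variety. For modular curves it is supplied by the Tate
conjecture for homomorphisms of abelian varieties. For modular varieties
of higher rank it would be an open case of the Tate conjecture in higher
codimension.

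\subsection{Organization}

In Section~\ref{sec:Q} we reduce Parshin's conjecture for a surface to a
property of Frobenius on zero-cycles. In Section~\ref{sec:drinfeld} we
prove this property for Drinfeld modular surfaces, and in
Section~\ref{sec:transfer} we transfer it to other surfaces.
Section~\ref{sec:finite} contains the proofs of Theorems~\ref{thm:E},
\ref{thm:S} and~\ref{thm:X}. Theorem~\ref{thm:orders} is proved in
Section~\ref{sec:orders}.

\section{Frobenius on the generic zero-cycles of a surface}\label{sec:Q}

The goal of this section is Proposition~\ref{prop:criterion}. We fix an
algebraically closed field $\Omega\supset\F_q$ of countably infinite
transcendence degree. A \emph{surface} is a reduced separated scheme of
finite type over $\F_q$ of pure dimension two.

\subsection{The group $Q(S)$}

Let $S$ be a surface. A point of $S(\Omega)$ is \emph{generic} if it lies
over a generic point of $S$. Set
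\[
Q(S)=\varinjlim_U\CH_0(U_\Omega)\otimes\Q,
\]
where $U$ runs over the dense open subschemes of $S$. By localization,
$Q(S)$ is the quotient of $\CH_0(S_\Omega)\otimes\Q$ by the span of the
non-generic points. It is a birational invariant, closely related to the
transcendental motive of Kahn, Murre and Pedrini \cite{KMP}.

The group $\Aut(\Omega/\F_q)$ acts on $S(\Omega)$ and on $Q(S)$. We write
$F$ for the action of $c\mapsto c^q$. On $S(\Omega)$ it agrees with the
Frobenius endomorphism $F_S$ of $S$.

\begin{defn}
The surface $S$ is \emph{$F$-bounded} if $P(F)=0$ on $Q(S)$ for some
nonzero $P\in\Q[z]$ whose complex roots all have absolute value at most
$q^{3/2}$.
\end{defn}

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item A surface $S$ is $F$-bounded over $\F_q$ if and only if
$S\otimes\F_{q^m}$ is $F$-bounded over $\F_{q^m}$.
\item If $S$ is irreducible and is rationally dominated by an $F$-bounded
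surface, then $S$ is $F$-bounded.
\item A product of two smooth projective geometrically connected curves
is $F$-bounded.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the two groups $Q$ coincide and $F$ is replaced by $F^m$.

In (2), we may pass to a component and shrink both surfaces, and so
assume that the map $S'\to S$ is finite and surjective. Push-forward then
gives a surjection $Q(S')\to Q(S)$ commuting with $F$.

In (3), we may assume that the curves have rational points $o_1,o_2$. Let
$J_1,J_2$ be their Jacobians. The class of $(s_1,s_2)$ in $Q$ equals that
of $([s_1]-[o_1])\times([s_2]-[o_2])$. Hence the exterior product gives a
surjection $J_1(\Omega)\otimes J_2(\Omega)\otimes\Q\to Q$, under which $F$
corresponds to $F_{J_1}\otimes F_{J_2}$. By Weil's theorem, this operator
is killed by a polynomial whose roots have absolute value $q$.
\end{proof}

\subsection{Curves over a function field}

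Let $X$ be a smooth projective curve over $k$, not necessarily
geometrically connected, and let $J=\Pic^0_{X/k}$. Choose a reduced model
$\cX$ of $X$, proper and flat over $C$. Put $Q(X)=Q(\cX)$, and call $X$
$F$-bounded if $\cX$ is. For an $\F_q$-embedding $x:k\to\Omega$, the curve
$X_x=X\otimes_{k,x}\Omega$ is a fiber of $\cX_\Omega\to C_\Omega$. Pushing
forward divisors from these fibers, we obtain
\[
\gamma_X:\bigoplus_xJ_x(\Omega)\otimes\Q\to Q(X).
\]

\begin{lem}\label{lem:corr}
The map $\gamma_X$ is surjective. If $X'$ is a second such curve with
Jacobian $J'$, then every $\alpha\in\Hom_k(J,J')\otimes\Q$ induces a unique
linear map $\alpha_*:Q(X)\to Q(X')$ with
$\alpha_*\gamma_X=\gamma_{X'}\alpha$. It commutes with
$\Aut(\Omega/\F_q)$, and its formation respects sums and compositions.
\end{lem}

\begin{proof}
A generic point $s$ lies on some $X_x$. The same component of $X_x$
contains a point $s_0$ lying over a closed point of $X$. Since $s_0$ is
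not generic, $[s]=\gamma_X([s]-[s_0])$. This proves surjectivity, and
hence uniqueness and the last assertion.

The space $\Hom_k(J,J')\otimes\Q$ is spanned by the homomorphisms induced
by integral curves $Y\subset X\times_kX'$ that are finite over both
factors. After we remove finitely many fibers, the closure of $Y$ is
finite and flat over both models. Flat pull-back followed by push-forward
then defines a map on $\CH_0$ over $\Omega$. This map sends non-generic
points to sums of non-generic points and commutes with
$\Aut(\Omega/\F_q)$. On each $X_x$ it restricts to the correspondence
$Y_x$.
\end{proof}

\begin{lem}\label{lem:factor}
Suppose that $J$ is isogenous to a factor of the product of the Jacobians
$J_1,\dots,J_h$ of $F$-bounded curves over $k$. Then $X$ is $F$-bounded.
\end{lem}

\begin{proof}
Write $\mathrm{id}_J=\sum\beta_i\alpha_i$, with $\alpha_i:J\to J_i$ and
$\beta_i:J_i\to J$ defined up to isogeny. Let $P$ be the product of the
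polynomials attached to the $h$ curves. Then
$P(F)=\sum\beta_{i*}P(F)\alpha_{i*}=0$ on $Q(X)$.
\end{proof}

\subsection{A criterion for Parshin's conjecture}

\begin{prop}\label{prop:criterion}
If $S$ is a smooth projective $F$-bounded surface, then
$H^i_\cM(S,\Q(j))=0$ for $i\ne2j$.
\end{prop}

\begin{proof}
We may assume that $S$ is connected, with function field $K$. For $j\le1$
the only possibly nonzero group in question is $\cO(S)^\times\otimes\Q$,
which vanishes. So let $j\ge2$. Take $P=\sum c_az^a$ as in the
definition, and let $\Gamma\in\CH^2(S\times S)\otimes\Q$ be the sum of the
graphs of the maps $F_S^a$ with coefficients $c_a$.

An embedding $K\to\Omega$ defines a generic point $s$. The restriction of
$\Gamma$ to $\Spec\Omega\times S$ is $P(F)[s]$, so it vanishes on
$U_\Omega$ for some dense open $U\subset S$. The kernel of
$\CH_0(U_K)\to\CH_0(U_\Omega)$ is torsion. Therefore, after shrinking $U$,
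the class $\Gamma$ vanishes on $U\times U$. We may assume that
$S\setminus U$ has pure dimension one. Let $\nu:D\to S$ be its
normalization. By localization,
\[
\Gamma=(\nu\times1)_*\Gamma_1+(1\times\nu)_*\Gamma_2
\]
with $\Gamma_1\in\CH^1(D\times S)\otimes\Q$ and
$\Gamma_2\in\CH^1(S\times D)\otimes\Q$.

Let $\Gamma$ act on $H^i_\cM(S,\Q(j))$ by
$\xi\mapsto\mathrm{pr}_{1*}(\Gamma\cdot\mathrm{pr}_2^*\xi)$. The action of
the first summand factors through $H^{i-2}_\cM(D,\Q(j-1))$, and that of
the second factors through $H^i_\cM(D,\Q(j))$. For $i\ne2j$ both groups
vanish by Harder's theorem \cite{Ha}. On the other hand, $F_S^*$ is the
Adams operation $\psi^q$ on $K$-theory, so it acts on $H^i_\cM(S,\Q(j))$ as
$q^j$ (see \cite{So,Ge}). Thus $\Gamma$ acts as $P(q^j)$, which is nonzero
because $q^j>q^{3/2}$.
\end{proof}

\section{A Stickelberger relation on Drinfeld modular surfaces}
\label{sec:drinfeld}

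This section is the heart of the paper. Its output is
Theorem~\ref{thm:M}, which we deduce from the relation in
Proposition~\ref{prop:stick}.

\subsection{Notation}

Let $\infty\in C(\F_q)$ and $A=H^0(C\setminus\{\infty\},\cO_C)$. Let
$I\subset A$ be a nonzero ideal divisible by two distinct primes. We also
regard $I$ as a divisor on $C$. Let $M=M_I$ be the moduli scheme of
Drinfeld $A$-modules of rank two, with characteristic prime to $I$ and
with a full level $I$ structure. It is a smooth affine curve over
$C\setminus(I\cup\{\infty\})$, hence a smooth affine surface over $\F_q$.
Its generic fiber has a smooth compactification $X_I$ over $k$
\cite[\S\S5, 9]{Dr1}. Let $J_I=\Pic^0_{X_I/k}$.

For an $\F_q$-algebra $R$, let $R\{\tau\}$ be the twisted polynomial ring
with $\tau c=c^q\tau$. Fix a nonzero $e\in(I^{-1}/A)^2$. A level structure
sends $e$ to a nowhere vanishing section, which trivializes the
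underlying line bundle. Hence a point of $M(R)$ has a unique
representative $(\psi,\lambda)$ of the following form.
\begin{itemize}
\item The map $\psi:A\to R\{\tau\}$ is an $\F_q$-algebra homomorphism, and
for $a\neq0$ the element $\psi_a$ has degree $2\deg a$ and an invertible
leading coefficient.
\item The level structure $\lambda:(I^{-1}/A)^2\to\psi[I](R)$ satisfies
$\lambda(e)=1$.
\end{itemize}

Let $s=(\phi,\lambda)\in M(\Omega)$ be generic. A finite $A$-submodule
$H\subset\phi(\Omega)$ is \emph{admissible} if $H\cap\phi[I]=0$. In that
case the quotient, with the induced level structure, is a point
$s/H\in M(\Omega)$. Summing over the admissible $H$ of order $q^d$ defines
a Hecke correspondence $\Theta_d$ on $X_I$. For a prime $v\nmid I$ of $A$,
let $T_v$ be the sum over all $H\cong A/v$, and let $\langle v\rangle$ be
the quotient by $\phi[v]$. These operators generate a commutative
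finite-dimensional subalgebra $\T\subset\End_k(J_I)\otimes\Q$. The usual
count of lattices gives
\begin{equation}\label{eq:euler}
\sum_{d\ge0}\Theta_dz^d=\prod_{v\nmid I}
\bigl(1-T_vz^{\deg v}+q^{\deg v}\langle v\rangle z^{2\deg v}\bigr)^{-1}.
\end{equation}
By Lemma~\ref{lem:corr} the algebra $\T$ acts on $Q(M)=Q(X_I)$, and
$\Theta_d[s]=\sum_H[s/H]$.

We use two consequences of Drinfeld's reciprocity law
\cite[\S11, Theorem~2]{Dr1}; see also \cite{GR}.
\begin{itemize}
\item[(D1)] For every homomorphism $\chi:\T\to\C$ and every $v\nmid I$, the
roots of $z^2-\chi(T_v)z+q^{\deg v}\chi(\langle v\rangle)$ have absolute
value $q^{\deg v/2}$.
\item[(D2)] The two-dimensional Galois representation attached to a
cuspidal automorphic representation of $\mathrm{GL}_2$ over $k$ with
Steinberg component at $\infty$ occurs in
$H^1_\et(X_{I,k^{\mathrm{sep}}},\overline\Q_\ell)$ for some $I$. Here the
correspondence is normalized so that the Steinberg representation
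corresponds to $H^1$ of a Tate curve.
\end{itemize}

\subsection{Statements}

\begin{thm}\label{thm:M}
The surface $M$ is $F$-bounded.
\end{thm}

\begin{prop}\label{prop:stick}
Let $s\in M(\Omega)$ be generic. For all sufficiently large $n$,
\[
\sum_{i,d\ge0,\ i+d\le n}\Theta_dF^i[s]=0\qquad\text{in }Q(M).
\]
\end{prop}

\subsection{The scheme of isogenies}

Fix a generic point $s=(\phi,\lambda_\phi)$. Its characteristic
$x:A\to\Omega$, given by the constant terms of $\phi$, is injective. Let
$Z_n$ be the $\Omega$-scheme whose points in an $\Omega$-algebra $R$ are the
triples $(\psi,\lambda_\psi,u)$, where $(\psi,\lambda_\psi)\in M(R)$ and
$u\in R\{\tau\}$ satisfy
\begin{equation}\label{eq:isog}
\deg u\le n,\qquad u\phi_a=\psi_au\quad(a\in A),\qquad
u\circ\lambda_\phi=\lambda_\psi.
\end{equation}
The last condition implies $u(1)=1$. Let $\pi:Z_n\to M_\Omega$ be the map
that forgets $u$.

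For $(\psi,\lambda)\in M(R)$, let $\bM(\psi)$ denote $R\{\tau\}$, viewed as
an $A\otimes R$-module. Here $R$ acts by left multiplication, and $a\in A$
acts by right multiplication by $\psi_a$.

\begin{lem}\label{lem:points}
The scheme $Z_n$ is finite and reduced, and
\[
\pi_*[Z_n]=\sum_{i+d\le n}\Theta_dF^i[s].
\]
\end{lem}

\begin{proof}
Take an $\Omega$-point of $Z_n$, and write $u=u'\tau^i$ with $u'$ separable.
Then $u'$ is an isogeny from the Drinfeld module $\phi^{(q^i)}$ of $F^i(s)$
to $\psi$, compatible with the level structures. Its kernel $H$ is
admissible of order $q^d$, where $i+d\le n$. It determines $u'$ because
$u'(1)=1$. Conversely, every such pair $(i,H)$ gives a point of $Z_n$, with
image $F^i(s)/H$. There are finitely many pairs. It remains to show that
the tangent space at each point is zero.

Consider a point over $\Omega[\epsilon]$, where $\epsilon^2=0$, with
components $\psi_a+\epsilon\dot\psi_a$ and $u+\epsilon\dot u$. The
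characteristic of $\psi$ is $y(a)=x(a)^{q^i}$. Since $\tau\epsilon=0$,
equation \eqref{eq:isog} gives
\begin{equation}\label{eq:tangent}
\dot u\,\phi_a-y(a)\,\dot u=\dot\psi_a\,u.
\end{equation}
Thus $A$ acts through $y$ on the class of $\dot u$ in
$\bM(\phi)/\Omega\{\tau\}u$.

This quotient has a filtration with the following graded pieces. For
$0\le b<i$ there is a line $\Omega\{\tau\}\tau^b/\Omega\{\tau\}\tau^{b+1}$, on
which $a$ acts as $x(a)^{q^b}$. The remaining piece is
$\Omega\{\tau\}\tau^i/\Omega\{\tau\}u$. It is killed by any $a$ that kills
$H$, because then $\phi^{(q^i)}_a\in\Omega\{\tau\}u'$. Choose a nonconstant
$a$ killing $H$. Since $x(a)$ is transcendental, $y(a)$ differs from $0$
and from $x(a)^{q^b}$ for $b<i$. So $y(a)$ is not an eigenvalue of $a$ on
the quotient. Therefore $\dot u=cu$ for some $c\in\Omega\{\tau\}$.

Now \eqref{eq:tangent} becomes $\dot\psi_a=c\psi_a-y(a)c$. As
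$\deg\dot\psi_a\le\deg\psi_a$, we get $c\in\Omega$. The condition
$(u+\epsilon\dot u)(1)=1$ forces $c=0$. Hence $\dot u=0$ and $\dot\psi=0$,
and the level structure $u\circ\lambda_\phi$ is constant as well.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:stick}}

We recall Drinfeld's description of Drinfeld modules by elliptic sheaves
\cite{Dr2}, \cite[\S3]{BlSt}. Let $\sigma$ denote pull-back by the
$q$-th power map of the base ring. To $(\psi,\lambda)\in M(R)$ is attached,
compatibly with base change, an increasing sequence $(\cF_j)_{j\in\Z}$ of
vector bundles of rank two on $C\times\Spec R$. Each $\cF_j$ restricts to
$\bM(\psi)$ away from $\infty$, and the following hold.
\begin{itemize}
\item[(a)] We have $\cF_{j+2}=\cF_j(\infty)$, and $\cF_j/\cF_{j-1}$ is a line
bundle on $\{\infty\}\times\Spec R$. The global sections of $\cF_j$ are the
elements of $R\{\tau\}$ of degree at most $j$.
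\item[(b)] Left multiplication by $\tau$ gives injections
$\tau:\tw\cF_j\to\cF_{j+1}$. Their cokernels are line bundles on the graph
of the characteristic.
\item[(c)] The map $m\mapsto m\circ\lambda$ identifies
$\cF_j|_{I\times\Spec R}$ with $\Hom_{\F_q}((I^{-1}/A)^2,R)$. It carries
$\tau$ to the $q$-th power map on $R$.
\end{itemize}

From now on write $Y=M_\Omega=\Spec R$. Let $(\cF_j)$ be attached to the
universal object on $Y$. Let $(\cG_j)$ be attached to $s$ and pulled back
to $Y$.

\medskip\noindent
\emph{Step 1: two vector bundles on $Y$.}
Let $\cH_n$ be the sheaf on $C\times Y$ of homomorphisms $\cF_0\to\cG_n$ that
send $\cF_{-1}$ into $\cG_{n-1}$. By (a), such a homomorphism sends $\cF_j$
into $\cG_{j+n}$ for all $j$. Similarly, let $\cH'_n$ be the sheaf of
homomorphisms that send $\tw\cF_j$ into $\cG_{j+n+1}$ for all $j$. Each of
these sheaves is the kernel of a surjection from a vector bundle to a line
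bundle on $\{\infty\}\times Y$. So both are vector bundles, and their
formation commutes with base change. Moreover $\cH_{n+2}=\cH_n(\infty)$, and
likewise for $\cH'_n$.

Define $\alpha:\cH_n\to\cH'_n$ and $\beta:\tw\cH_n\to\cH'_n$ by
$\alpha(h)=h\circ\tau$ and $\beta(g)=\tau\circ g$. By (b) applied to $(\cG_j)$,
the map $\beta$ is injective and is an isomorphism away from
$\{x\}\times Y$. Its cokernel is isomorphic to
\[
\cN=(\tw\cF_0)^\vee|_{\{x\}\times Y}.
\]
This is a vector bundle of rank two on $Y$.

For large $n$, the groups $H^1$ of $\cH_n(-I)$ and $\cH'_n(-I)$ vanish by
Serre's theorem. Fix such an $n$. Then
\[
W=H^0(C\times Y,\cH_n(-I)),\qquad W'=H^0(C\times Y,\cH'_n(-I))
\]
are finite projective $R$-modules whose formation commutes with base
change. By the Riemann--Roch theorem $W$ has constant rank, say $w$. Since
$x$ does not lie on $I$, we have an exact sequence
\begin{equation}\label{eq:W}
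0\to\tw W\xrightarrow{\beta}W'\to\cN\to0.
\end{equation}

\medskip\noindent
\emph{Step 2: equations for $Z_n$.}
By (c), the two level structures give an isomorphism
$\eta:\cF_0|_{I\times Y}\to\cG_n|_{I\times Y}$ that commutes with $\tau$. Lift it
to a section $h_0$ of $\cH_n$; this is possible as $H^1(\cH_n(-I))=0$. For an
$R$-algebra $R'$ and $h\in W\otimes_RR'$, put
\[
\Phi(h)=\beta(\tw(h_0+h))-\alpha(h_0+h).
\]
This section vanishes along $I$, so it lies in $W'\otimes_RR'$. Thus $\Phi$
is a section of the pull-back of $W'$ to the total space $\mathbb W$ of $W$.

We claim that the zero scheme of $\Phi$ is $Z_n$. The equation $\Phi(h)=0$
says that $h_0+h:\bM(\psi)\to\bM(\phi)$ commutes with $\tau$. It is then of
the form $m\mapsto mu$, where $u$ is the image of $1$. Its $A$-linearity
means that $u\phi_a=\psi_au$. By (a) we have $\deg u\le n$. Its agreement
with $\eta$ means that $u\circ\lambda_\phi=\lambda_\psi$. Conversely, let $u$
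satisfy \eqref{eq:isog}. Then $m\mapsto mu$ sends $H^0(\cF_j)$ into
$H^0(\cG_{j+n})$ for all $j$. Since $\cF_j$ is globally generated for large
$j$, this map is a section of $\cH_n$. It agrees with $\eta$ along $I$,
which proves the claim.

\medskip\noindent
\emph{Step 3: a Chern class.}
Since $Y$ is affine, we can split \eqref{eq:W}. Write
$\Phi=(\Phi_1,\Phi_2)$ according to $W'=\tw W\oplus\cN$. Let
$Y'\subset\mathbb W$ be the zero scheme of $\Phi_1$. Locally on $Y$, choose
linear coordinates $h_1,\dots,h_w$ on $\mathbb W$. The equations of $Y'$ then
have the form
\[
h_b^q=(\text{a polynomial of degree at most one in }h_1,\dots,h_w),
\qquad1\le b\le w.
\]
So $Y'\to Y$ is finite and locally free of degree $q^w$. In particular $Y'$
is Cohen--Macaulay of pure dimension two.

The scheme $Z_n\subset Y'$ is the zero scheme of the section $\Phi_2$ of the
rank two bundle $\cN_{Y'}$. It has dimension zero by
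Lemma~\ref{lem:points}, so this section is regular. Hence the class of
$Z_n$ in $\CH_0(Y')$ is $c_2(\cN_{Y'})\cap[Y']$
\cite[Proposition~14.1]{Fu}. Pushing forward along the finite map
$Y'\to Y$, we get
\[
\pi_*[Z_n]=q^w\,c_2(\cN)\cap[Y]\qquad\text{in }\CH_0(Y).
\]

The universal bundle $\tw\cF_0$ is defined on $C\times M$. Therefore $\cN$ is
the base change, along $x:k\to\Omega$, of a vector bundle on
$M\otimes_{\F_q}k$. So $c_2(\cN)\cap[Y]$ is the base change of a zero-cycle on
$M\otimes_{\F_q}k$. The residue fields of the points of this cycle have
transcendence degree one over $\F_q$, so none of these points lies over a
generic point of $M$. Thus $\pi_*[Z_n]=0$ in $Q(M)$, and
Lemma~\ref{lem:points} finishes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:M}}

The group $\Aut(\Omega/\F_q)$ has finitely many orbits on the generic
points of $M(\Omega)$, and it commutes with $F$ and with $\T$. So
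Proposition~\ref{prop:stick} gives an integer $n_0$ such that
\begin{equation}\label{eq:relation}
\sum_{i+d\le n}\Theta_dF^i=0\quad\text{on }Q(M)\qquad(n\ge n_0).
\end{equation}
Since $\Theta_0=1$, this is a monic equation for $F$ over $\T$. Hence $\T$
and $F$ generate a commutative finite-dimensional subalgebra of
$\End(Q(M))$. Let $\mu\in\C$ be a root of the minimal polynomial of $F$ over
$\Q$. There is a homomorphism $\chi$ from this subalgebra to $\C$ with
$\chi(F)=\mu$.

Suppose that $|\mu|>q^{3/2}$. Applying $\chi$ to \eqref{eq:relation} and
dividing by $\mu^n$, we obtain
\[
\sum_{m=0}^n\Bigl(\sum_{d=0}^m\chi(\Theta_d)\Bigr)\mu^{-m}=0\qquad(n\ge n_0).
\]
These are partial sums, at $z=\mu^{-1}$, of the power series
$(1-z)^{-1}\sum_d\chi(\Theta_d)z^d$. By (D1), the Euler product
\eqref{eq:euler} for $\chi$ is dominated by the square of the zeta function
of $C$ evaluated at $q^{1/2}|z|$. It therefore converges absolutely for
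$|z|<q^{-3/2}$, and its value there is nonzero. This is a contradiction.
\qed

\section{Elliptic surfaces and K3 surfaces}\label{sec:transfer}

We now pass from Drinfeld modular surfaces to the surfaces in
Theorems~\ref{thm:S} and~\ref{thm:X}. The two lemmas of this section are
known, and we include their proofs for completeness.

\subsection{Curves satisfying \textup{(H)}}

For elliptic curves, the next lemma is Drinfeld's modularity theorem
\cite[\S8]{GR}.

\begin{lem}\label{lem:modular}
Let $B$ be a simple abelian variety over $k$ such that $\End_k(B)\otimes\Q$
contains a field $L$ of degree $\dim B$. Suppose that $B$ has split totally
toric reduction at $\infty\in C(\F_q)$. Then $B$ is isogenous to a factor
of $J_I$ for some $I$.
\end{lem}

\begin{proof}
We use the theorem of Zarhin and Mori \cite{Za}, \cite[Chapter~XII]{MB}:
the rational Tate modules of abelian varieties over $k$ are semisimple,
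and their homomorphisms are spanned by homomorphisms of abelian varieties.

The group $H^1_\et(B_{k^{\mathrm{sep}}},\overline\Q_\ell)$ is a direct sum of
two-dimensional representations, indexed by the embeddings of $L$. Let
$\rho$ be one of them. By rigid uniformization, its restriction to the
decomposition group at $\infty$ is an extension of $\overline\Q_\ell(-1)$ by
$\overline\Q_\ell$. Inertia acts nontrivially on it, since the monodromy
pairing is nondegenerate. So this restriction is isomorphic to $H^1$ of a
Tate curve. In particular $\rho$ is indecomposable, hence irreducible. The
character $(\det\rho)(1)$ is trivial at $\infty$, so it has finite order by
class field theory.

By the Langlands correspondence and its compatibility with the local
correspondence \cite[Th\'eor\`eme~VI.9, Corollaire~VII.5]{La}, the
representation $\rho$ comes from a cuspidal representation with Steinberg
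component at $\infty$. By (D2), it occurs in $H^1$ of some $X_I$. The
theorem of Zarhin and Mori now gives a nonzero homomorphism $B\to J_I$.
\end{proof}

\begin{prop}\label{prop:H}
A curve $X$ over $k$ satisfying \textup{(H)} is $F$-bounded.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:basic}(1) and (2), we may replace $k$ by a finite
extension and $\F_q$ by its field of constants. So we may assume that the
Jacobian of $X$ is isogenous to a product of geometrically simple abelian
varieties, each with semistable reduction everywhere and with all its
endomorphisms defined over $k$. We may also assume that the factors of the
first kind in (H) are constant. By Lemma~\ref{lem:factor}, it suffices to
show that, after a further extension, each factor $B$ is isogenous to a
factor of the Jacobian of an $F$-bounded curve.

If $B$ is constant, it is a quotient of the Jacobian of a constant curve.
That curve is $F$-bounded by Lemma~\ref{lem:basic}(3).

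Otherwise, a field $L$ of degree $\dim B$ acts on $B$ up to isogeny, and the
reduction of $B$ at some place $\infty$ contains a nonzero torus. The
rational character group of this torus is an $L$-vector space, so the
reduction is totally toric. After a constant field extension, the torus is
split and $\infty$ is rational. Now apply Lemma~\ref{lem:modular} and
Theorem~\ref{thm:M}. The place $\infty$ is allowed to depend on $B$.
\end{proof}

\subsection{Surfaces that are not of general type}

\begin{lem}\label{lem:K3}
Let $S$ be a K3 surface over $\Fbar_q$. There is a smooth proper family of
connected curves of genus at most one, over an irreducible curve, whose
total space dominates $S$.
\end{lem}

\begin{proof}
By Deligne \cite{De}, $S$ is the special fiber of a smooth projective
scheme $\cS$ over a discrete valuation ring of characteristic zero. The
generic fiber is a K3 surface. Let $\cO$ be the local ring of $\cS$ at the
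generic point of $S$, and let $\xi\in\cS(\cO)$ be the canonical point.

In characteristic zero, a projective K3 surface is covered by a family of
curves of geometric genus one \cite[Appendix]{MM}, \cite[Theorem~A]{CG}.
So, over a finite extension of the fraction field of $\cO$, there is a
nonconstant map from a smooth pointed curve of genus one to $\cS$ that sends
the marked point to $\xi$. The stack of stable maps of given degree is
proper \cite{AO}. Hence, after a further extension, this map extends to a
stable map over a discrete valuation ring dominating $\cO$.

The special fiber of the stable map is a connected nodal curve of
arithmetic genus one. Its image is connected, is not a point, and contains
the reduction of $\xi$. So some component maps nonconstantly, with image
passing through the reduction of $\xi$, which lies over the generic point
of $S$. Normalize this component over an algebraically closed field and
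spread out. We get a smooth proper family $\cY\to B$ of connected curves of
genus at most one, over an irreducible variety $B$ over $\Fbar_q$. We also
get a dominant morphism $\cY\to S$ that is nonconstant on every fiber.

Choose two closed points of $B$ whose fibers have different images, and an
irreducible curve in $B$ through both. The restriction of $\cY$ to this
curve dominates $S$.
\end{proof}

\begin{prop}\label{prop:kappa}
A smooth projective geometrically connected surface $S$ that is not of
general type is $F$-bounded.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:basic}, we may enlarge $\F_q$ and replace $S$ by a surface
that dominates it. By the classification of Bombieri and Mumford \cite{BM},
a minimal model of $\overline S$ is birationally ruled, quasi-elliptic,
elliptic, abelian, or K3.

In the first two cases $\overline S$ is dominated by the product of a curve
with $\mathbb P^1$. An abelian surface is dominated by the square of a
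curve. In these cases we apply Lemma~\ref{lem:basic}(3). In the other
cases, by Lemma~\ref{lem:K3}, $\overline S$ is dominated by a model of a
smooth curve of genus at most one over a function field. Such a curve
descends to a global field and satisfies (H), so
Proposition~\ref{prop:H} applies.
\end{proof}

\section{Proofs of the finiteness theorems}\label{sec:finite}

It remains to combine the rational vanishing with the known results on
torsion.

\subsection{Curves over finite fields}

We use the following results of Quillen, Harder and Soul\'e; see
\cite[IV.6 and VI.6]{We}.
\begin{itemize}
\item[(C1)] If $Z$ is of finite type over $\F_q$ and of dimension at most
one, then $G_n(Z)$ is finitely generated, and it is finite for $n\ge2$.
\item[(C2)] Let $D$ be a smooth projective geometrically connected curve
over a finite field $\kappa$, and let $m\ge1$. Then $K_{2m}(D)$ has order
$|L(h^1(D),-m)|$ and injects into $K_{2m}(\kappa(D))$. The torsion subgroup
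of $K_{2m-1}(\kappa(D))$ is $K_{2m-1}(\kappa)$, which is cyclic of order
$|\kappa|^m-1$.
\end{itemize}
For a reduced curve $Z$ over $\F_q$ there is a localization sequence
\begin{equation}\label{eq:fiber}
\bigoplus_yK_n(\kappa(y))\to G_n(Z)\to\bigoplus_DK_n(\F_q(D))\to
\bigoplus_yK_{n-1}(\kappa(y)),
\end{equation}
where $y$ runs over the closed points and $D$ over the irreducible
components.

\begin{lem}\label{lem:rank}
If $Z$ is a reduced projective curve over $\F_q$, then $G_1(Z)$ has rank
$b_1(\Gamma(Z))$.
\end{lem}

\begin{proof}
The Jacobians of the components of the normalization $\widetilde Z$ have
finitely many rational points. So \eqref{eq:fiber} identifies
$G_1(Z)\otimes\Q$ with the space of $\Q$-divisors on $\widetilde Z$ that have
degree zero on each component and push forward to zero on $Z$. These
divisors are supported over the singular points. Weighting each point by
its degree over $\F_q$ identifies this space with $H_1(\Gamma(Z),\Q)$.
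\end{proof}

\subsection{Proofs of Theorems~\ref{thm:E}, \ref{thm:S} and~\ref{thm:X}}

\begin{prop}\label{prop:finite}
The assertions of Theorem~\ref{thm:S} hold for every smooth projective
connected $F$-bounded surface $S$.
\end{prop}

\begin{proof}
By \cite[Theorem~2.2]{KY}, for $j\ge2$ and $i\ne2j$ the group
$H^i_\cM(S,\Z(j))$ is the direct sum of a finite group and a uniquely
divisible group. The second summand is zero by
Proposition~\ref{prop:criterion}. For $j\le1$ and $i\ne2j$, finiteness is
clear. The groups $\CH^j(S)$ are finitely generated: for $j=1$ this is the
theorem of the base, and for $j=2$ it is a theorem of Bloch and of Kato and
Saito, also recorded in \cite[Theorem~2.2]{KY}.

The motivic spectral sequence \cite{FS,Le} gives a finite filtration of
$K_n(S)$. Its graded pieces are subquotients of the groups
$H^{2j-n}_\cM(S,\Z(j))$ with $0\le j\le n+2$. Hence $K_n(S)$ is finite for
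$n\ge1$, and $K_0(S)$ is finitely generated. For assertion (2), choose a
common dense open subscheme of $S$ and $S'$, and use localization and (C1).
\end{proof}

Theorem~\ref{thm:S} follows from Propositions~\ref{prop:kappa}
and~\ref{prop:finite}. Theorem~\ref{thm:E} is a special case of
Theorem~\ref{thm:X}, which we now prove.

\begin{proof}[Proof of Theorem~\ref{thm:X}]
By Propositions~\ref{prop:H} and~\ref{prop:finite}, the assertions of
Theorem~\ref{thm:S} hold for $\cX$. In particular $K_n(\cX)$ is finite for
$n\ge1$. Assertion (1) of Theorem~\ref{thm:E} then follows from the
localization sequence \eqref{eq:loc} for $\cX$.

By (C1), the target of $\partial_n$ is a direct sum of finitely generated
groups. So a divisible subgroup of $K_n(X)$ lies in the finite group
$\Ker\partial_n$, and is zero. This proves (2). Assertion (3) follows from
(1), (C1) and Lemma~\ref{lem:rank}.

Since $H^3_\cM(\cX,\Z(2))$ is finite, the boundary map
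$SK_1(X)\to\bigoplus_\wp\CH_0(\cX_\wp)$ has finite kernel. The degree of its
$\wp$-component is, up to sign, the valuation at $\wp$ of the norm. So
$V(X)$ maps to zero-cycles of degree zero. Each $\cX_\wp$ is a connected
projective curve over a finite field, so its group of zero-cycles of degree
zero is torsion. This proves (4).
\end{proof}

\section{Orders of the kernels and cokernels}\label{sec:orders}

In this section $f:\cE\to C$ is assumed not to be smooth. We prove
Theorem~\ref{thm:orders}, and then show that the factor $\Reg_1$ can be
nontrivial.

\subsection{Notation}

Let $\iota:C\to\cE$ be the zero section. By \cite[\S\S6.3--6.4]{KY}, the
groups $H^i_\et(\cEbar,\Z_\ell)$ are torsion free for $\ell\ne p$, we have
$\Pic^0_{\cE/\F_q}=\Pic^0_{C/\F_q}$, and
\begin{equation}\label{eq:h2}
|L(h^2(\cE),1-m)|=(q^m-1)^2\,\Pi_m\,|L(E,1-m)|\qquad(m\ge1).
\end{equation}
The groups $H^i_\cM(\cE,\Z(j))$ with $i\ne2j$ are finite by
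Theorem~\ref{thm:S}. Their torsion subgroups are computed in
\cite[Theorem~2.2 and \S6.4]{KY}. The only ones that can be nonzero are the
following, where $m\ge1$:
\begin{equation}\label{eq:table}
\begin{array}{ll}
H^1_\cM(\cE,\Z(m)),\ H^5_\cM(\cE,\Z(m+2))&\text{of order }q^m-1,\\[2pt]
H^2_\cM(\cE,\Z(m+1)),\ H^4_\cM(\cE,\Z(m+2))&\text{of order }|L(h^1(C),-m)|,\\[2pt]
H^3_\cM(\cE,\Z(m+1))&\text{of order }|L(h^2(\cE),1-m)|.
\end{array}
\end{equation}

We write $\Fil^j$ for the filtration on $K$-groups given by the motivic
spectral sequence. It is defined by the dimension of supports
\cite{FS,Le}. Thus push-forward by a finite morphism of codimension $c$
sends $\Fil^j$ to $\Fil^{j+c}$, compatibly with push-forward on motivic
cohomology.

\subsection{Lemmas}

\begin{lem}\label{lem:even}
For $m\ge1$, the map $(f^*,\iota_*):K_{2m}(C)^{\oplus2}\to K_{2m}(\cE)$ is an
isomorphism, and $K_{2m}(\cE)\to K_{2m}(E)$ is injective. The motivic
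spectral sequence of $\cE$ degenerates.
\end{lem}

\begin{proof}
The composite of $(f^*,\iota_*)$ with $(\iota^*,f_*)$ is a $2\times2$ matrix
over $K_0(C)$. Its diagonal entries are $1$. Its other entries, $f_*1$ and
$\iota^*\iota_*1$, have rank zero and so are nilpotent. Hence $(f^*,\iota_*)$
is injective, and the same holds over $\Spec k$.

By \eqref{eq:table} we have $|K_{2m}(\cE)|\le|L(h^1(C),-m)|^2$. Together with
(C2), this proves the first two assertions. It also shows that no nonzero
differential enters or leaves a term contributing to $K_{2m}(\cE)$ with
$m\ge1$. The only other possible differential is
$H^1_\cM(\cE,\Z(1))\to H^4_\cM(\cE,\Z(2))$. It vanishes because units lift to
$K_1$.
\end{proof}

Let $B_m\subset K_{2m-1}(\cE)$ be the image of the torsion subgroup of
$\bigoplus_\wp G_{2m-1}(\cE_\wp)$.

\begin{lem}\label{lem:odd}
The index of $B_m$ in $K_{2m-1}(\cE)$ is
\[
(q^m-1)^2\,|T'_{(m)}|\cdot|L(E,1-m)|.
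\]
\end{lem}

\begin{proof}
Put $n=2m-1$. By Lemma~\ref{lem:even}, the graded pieces of $K_n(\cE)$ in
degrees $m$, $m+1$ and $m+2$ are
\[
H^1_\cM(\cE,\Z(m)),\qquad H^3_\cM(\cE,\Z(m+1)),\qquad H^5_\cM(\cE,\Z(m+2)).
\]
By \eqref{eq:fiber} and (C2), the group $B_m$ is generated by two kinds of
subgroups:
\begin{itemize}
\item the images of $K_n(\kappa(y))$, for closed points $y\in\cE$;
\item the images of $K_n(\F_D)\to K_n(\widetilde D)\to K_n(\cE)$, where
$\widetilde D$ is the normalization of a component $D$ of a closed fiber.
\end{itemize}
In particular, the order of $B_m$ is prime to $p$.

The subgroups of the first kind lie in $\Fil^{m+2}$, which has order
$q^m-1$. Each maps onto $K_n(\F_q)$ under push-forward, because norm maps of
finite fields are surjective on $K_n$. So they generate $\Fil^{m+2}$. The
subgroups of the second kind lie in $\Fil^{m+1}$. Hence the index of $B_m$
is $(q^m-1)|N|$, where $N$ is the quotient of $H^3_\cM(\cE,\Z(m+1))$ by the
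images of the groups $H^1_\cM(\Spec\F_D,\Z(m))$.

By \eqref{eq:table} and \eqref{eq:h2}, the $p$-part of $|N|$ is that of
$L(E,1-m)$. Now let $\ell\ne p$. The cycle map is compatible with
push-forward, and by the Beilinson--Lichtenbaum theorem (see \cite{GL} and
\cite[Theorem~2.2]{KY}) it gives
\[
H^3_\cM(\cE,\Z(m+1))\otimes\Z_\ell\cong H^3_\et(\cE,\Z_\ell(m+1))
\cong H^2_\et(\cEbar,\Z_\ell(m+1))_G.
\]
The second isomorphism holds because $H^3_\et(\cEbar,\Z_\ell(m+1))$ is
torsion free of nonzero weight. In the same way,
$H^1_\cM(\Spec\F_D,\Z(m))\otimes\Z_\ell$ is the group of coinvariants of
$H^0_\et(\widetilde D\otimes\Fbar_q,\Z_\ell(m))$, and it maps to the group
above by the Gysin map. Therefore
\[
N\otimes\Z_\ell\cong\Lambda(m)_G,
\]
where $\Lambda$ is the quotient of $H^2_\et(\cEbar,\Z_\ell(1))$ by the classes
of the components of the fibers.

Since $\Pic^0_{\cE/\F_q}=\Pic^0_{C/\F_q}$, the quotient of $\NS(\cEbar)$ by
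these classes is $\Pic(E_{k\Fbar_q})\cong\Z\oplus E(k\Fbar_q)$. By Kummer
theory, the cokernel of $\NS(\cEbar)\otimes\Z_\ell\to H^2_\et(\cEbar,\Z_\ell(1))$
is torsion free. So $\Lambda_\tors\cong T\otimes\Z_\ell$. By the Leray spectral
sequence (see \cite[\S6.3]{KY}),
\[
\det(1-q^{-s}\Frob;\,\Lambda(-1)\otimes\Q)=(1-q^{1-s})L(E,s).
\]
As $\Lambda(m)\otimes\Q$ has nonzero weight, the invariants of $\Lambda(m)$ are
those of its torsion subgroup. With $|\ |_\ell$ the $\ell$-adic absolute
value, it follows that
\[
|\Lambda(m)_G|=|(T\otimes\Z_\ell(m))^G|\cdot
\bigl|(1-q^{-m})L(E,m+1)\bigr|_\ell^{-1}.
\]
By the functional equation, $L(E,m+1)$ and $L(E,1-m)$ differ by a sign and
a power of $q$. Multiplying over all primes, we find
$|N|=(q^m-1)|T'_{(m)}|\cdot|L(E,1-m)|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:orders}}

Assertion (1) follows from \eqref{eq:loc}, Lemma~\ref{lem:even} and (C2).

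By \eqref{eq:loc}, the group $\Coker\partial_{2m}$ is a subgroup of
$K_{2m-1}(\cE)$ with quotient $\Ker\partial_{2m-1}$. By the definition of
$\Reg_m$, it contains $B_m$ with index $\Reg_m$. So (2) follows from
Lemma~\ref{lem:odd}.

Finally, Lemma~\ref{lem:even}, \eqref{eq:table} and \eqref{eq:h2} give
\[
|K_{2m-1}(\cE)|=(q^m-1)^4\,\Pi_m\,|L(E,1-m)|.
\]
Dividing by the order in (2) proves (3). \qed

\subsection{An example}

\begin{exa}\label{ex:reg}
Let $k=\F_5(t)$, and let $E$ be the curve
\[
y^2=x^3+x^2+t^6-1.
\]
Its discriminant is a nonzero constant times $t^{12}-1$, and it has good
reduction at $t=\infty$. So all fibers of $\cE$ are geometrically integral.
Let $O$ be the origin and let $P=(3,t^3)\in E(k)$.

Each of $P$ and $O$ defines a homomorphism $K_1(\cE)\to\F_5^\times$, by
pull-back to $C=\mathbb P^1$ followed by push-forward to $\Spec\F_5$. Let
$\delta$ be the quotient of the first by the second, composed with
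$\bigoplus_\wp G_1(\cE_\wp)\to K_1(\cE)$. It vanishes on the image of
$\partial_2$.

An element $g\in G_1(\cE_\wp)$ determines a unit $u_g$ on the smooth locus
of $\cE_\wp$. Both sections meet the fiber transversally in this locus.
Hence $\delta(g)$ is the norm to $\F_5$ of $u_g(P)/u_g(O)$. If $g$ is
torsion, then $u_g$ is constant and $\delta(g)=1$. Thus $\delta$ factors
through a group of order $\Reg_1$.

The fiber at $t=1$ is the nodal cubic $y^2=x^2(x+1)$. The function
$u=(y-x)/(y+x)$ has a simple zero on one branch of the node, a simple pole
on the other, and no further zeros or poles. By \eqref{eq:fiber} it equals
$u_g$ for some $g$. We have $u(O)=1$ and $u(P)=u(3,1)=2$, and $2$ generates
$\F_5^\times$. So $\delta$ is surjective, and $4$ divides $\Reg_1$.
\end{exa}

\end{document}
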